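\documentclass[12pt, a4paper]{amsart}
\usepackage[left=3cm, right=3cm, top=2.5cm, bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbf{R}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Cone}{\mathscr{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title[Type I groups and cocompact amenable subgroups]{Type~I groups, ground states and cocompact amenable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
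We give a short proof of the theorem of Caprace, Kalantar and Monod that a type~I hyperbolic locally compact group with a uniform lattice has a cocompact amenable subgroup. The proof uses no boundary representation, and needs neither a lattice nor unimodularity. It rests on a Perron--Frobenius argument: in a Hecke $C^*$-algebra of type~I, the norm is comparable to a linear functional on the cone of non-negative functions. In a final section, we deduce from the same estimate that every $\sigma$-compact locally compact group of type~I has a cocompact amenable subgroup, which confirms a conjecture of those authors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Type~I groups}
A locally compact group is of \textbf{type~I} if each of its unitary representations generates a type~I von Neumann algebra. Since the work of J.~Glimm~\cite{Glimm}, this condition has been understood as the limit beyond which one cannot hope to list the irreducible representations. For a discrete group, E.~Thoma~\cite{Thoma} showed that it forces the existence of an abelian subgroup of finite index.

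P.-E.~Caprace, M.~Kalantar and N.~Monod proposed a non-discrete counterpart: a second countable group of type~I should have a cocompact amenable subgroup~\cite[Conjecture~A]{CKM}. Their main result~\cite[Theorem~B]{CKM} confirms this for hyperbolic groups that admit a uniform lattice. Our first purpose is to give a short proof of that result, in which the lattice plays no role.

\begin{thmintro}\label{thm:main}
Every hyperbolic locally compact group of type~I has a closed cocompact amenable subgroup.
\end{thmintro}

The proof in~\cite{CKM} has three components. The first is the weak equivalence of all Koopman representations on the Gromov boundary. The second is the work of \L.~Garncarek~\cite{Garncarek}, following Bader--Muchnik~\cite{BadMuch}, which shows that the Patterson--Sullivan representations of the lattice are irreducible and classifies them. The third is a geometric study of the groups all of whose word metrics are roughly similar. M.~Glasner~\cite{Glasner} extended the second component to second countable unimodular hyperbolic groups, and thereby obtained Theorem~\ref{thm:main} for those groups. For groups acting on trees, C.~Houdayer and B.~Morando~\cite[Appendix]{HM} have given a von Neumann algebraic proof based on~\cite{HR}.

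The argument below uses none of these results. It consists in comparing two estimates for the norm of a sum of Hecke operators.

\subsection{Norms of Hecke operators}
Standard structure theory reduces Theorem~\ref{thm:main} to the case of a totally disconnected locally compact group, or \textbf{tdlc group} for short. Let $U$ be a compact open subgroup of such a group $G$. The \textbf{Hecke operator} $T_g$ is the compression of $\lambda(g)$ to the space of $U$-invariant vectors of the left regular representation $\lambda$. Let $A$ be the $C^*$-algebra generated by the operators $T_g$, and let $\Cone\subseteq A$ be the closed convex cone that they generate. If $G$ is of type~I, then $A$ is GCR (see Section~\ref{sec:prelim}).

\begin{thmintro}\label{thm:norm}
Let $G$ be a $\sigma$-compact tdlc group and $U\leq G$ be a compact open subgroup. If $A$ is GCR, then there are a state $\varphi$ on $A$ and a constant $C>0$ such that
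\[
\|a\|\leq C\varphi(a)\qquad\text{for all } a\in\Cone .
\]
\end{thmintro}

In particular, a sum of $N$ elements of $\Cone$ of norm one has norm at least $N/C$. On the other hand, if $G$ is non-amenable and hyperbolic, then any $N$ distinct $U$-orbits in the Gromov boundary give rise to such a sum with norm at most $2\sqrt N$, by the classical estimate of R.~Powers~\cite{Powers}. Hence $U$ has finitely many orbits in the boundary, and the stabilizer of a boundary point is the subgroup required by Theorem~\ref{thm:main}.

\subsection{Beyond hyperbolic groups}
The proof of Theorem~\ref{thm:main} is complete at the end of Section~\ref{sec:hyp}. In Section~\ref{sec:conj}, we replace the Gromov boundary by a space of positive superharmonic functions. This establishes Conjecture~A of~\cite{CKM} in general.

\begin{thmintro}\label{thm:conj}
Every $\sigma$-compact locally compact group of type~I has a closed cocompact amenable subgroup.
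\end{thmintro}

Two earlier results are close in spirit to this approach. N.~Monod~\cite{Monod} obtained a cocompact amenable subgroup from the commutativity of a Hecke algebra. In~\cite[Proposition~6.5]{CKM}, transitivity on a boundary is deduced from the assumption that the Hecke algebra has finite-dimensional image in a Koopman representation; see also C.~Nebbia~\cite{Nebbia} for CCR groups acting on trees.

\section{Preliminaries}\label{sec:prelim}

\subsection{GCR algebras}
We use the type~I condition through the following classical facts. A $\sigma$-compact locally compact group $G$ is of type~I if and only if $C^*(G)$ is \textbf{GCR}, or postliminal (Glimm's theorem, see~\cite[Theorem~8.F.3]{BH}). Quotients and $C^*$-subalgebras of a GCR algebra are GCR~\cite[4.3.5]{Dixmier}. The image of a GCR algebra under an irreducible representation contains all compact operators~\cite[4.3.7]{Dixmier}.

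\subsection{Hecke operators}\label{sec:Hecke}
Let $G$ be a $\sigma$-compact tdlc group and $U\leq G$ be a compact open subgroup. We normalize the left Haar measure $dx$ by $\vol(U)=1$, and write $(\lambda(g)\xi)(x)=\xi(g^{-1}x)$ for $\xi\in L^2(G)$. The operator $p=\int_U\lambda(u)\,du$ is the orthogonal projection onto the subspace $\Hs\subseteq L^2(G)$ of functions that are constant on each coset $Ux$. We view $T_g=p\lambda(g)p$ as an operator on $\Hs$. It depends only on the double coset $UgU$, and we have
\begin{equation}\label{eq:product}
T_e=1,\qquad T_g^*=T_{g^{-1}},\qquad T_gT_x=\int_U T_{gux}\,du .
\end{equation}
Moreover $T_g\neq 0$, since $\langle T_g\one_U,\one_{Ug}\rangle=\vol(gU\cap Ug)>0$.

By~\eqref{eq:product}, the cone $\Cone$ is stable under products and adjoints, and its linear span is dense in $A$. Since there are countably many double cosets, $A$ is separable. Since $p\lambda(g)p=\lambda(\one_U)\lambda(\one_{gU})$, the algebra $A$ is isomorphic to a $C^*$-subalgebra of $C^*_r(G)$. It is thus GCR whenever $G$ is of type~I.

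Given a positive functional $\psi$ on $A$, we write $\psi(g)$ for $\psi(T_g)$. We call $\psi$ \textbf{pointwise positive} if $\psi(g)\geq 0$ for all $g\in G$, or equivalently if $\psi\geq 0$ on $\Cone$. An example is the state $\tau(a)=\langle a\one_U,\one_U\rangle$, for which $\tau(g)=\one_U(g)$. The second assertion of the next lemma is the familiar spectral radius formula going back to H.~Kesten~\cite{Kesten}.

\begin{lem}\label{lem:tau}
The state $\tau$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\psi$ is pointwise positive, then $\psi(1)\tau(a)\leq\psi(a)$ for all $a\in\Cone$.
\item For every positive operator $b\in A$, we have $\|b\|=\lim_n\tau(b^n)^{1/n}$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to check (i) for $a=T_g$. It is an equality if $g\in U$, and the left hand side vanishes otherwise.

Every $a\in A$ commutes with right translations. Thus $a\one_U=0$ implies $a\one_{Ux}=0$ for all $x$, whence $a=0$. In other words, $\tau$ is faithful. The spectral measure of $b$ with respect to $\tau$ therefore has full support in the spectrum of $b$, and (ii) follows.
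\end{proof}

Finally, we fix a finite measure $\mu$ on $G$ which is bi-$U$-invariant, invariant under inversion, and such that $\mu(Ug)>0$ for all $g$. For instance, take a strictly positive bi-$U$-invariant function $f\in L^1(G)$ and add to $f(x)\,dx$ its image under inversion. The operator
\[
m=\int_G T_g\,d\mu(g)
\]
is self-adjoint and belongs to $\Cone$. After adding to $\mu$ a large multiple of the Haar measure of $U$ and rescaling, we may assume that \emph{$m$ is a positive operator of norm one}.

\section{Ground states and norms of Hecke operators}\label{sec:ground}

The goal of this section is to prove Theorem~\ref{thm:norm}. We retain the notation of Section~\ref{sec:Hecke}. A state $\varphi$ on $A$ is called a \textbf{ground state} if $\varphi(m)=1$.

\subsection{Ground states are pointwise positive}
The first lemma comes from replacing a vector by its modulus, as in the Perron--Frobenius theorem or in the majorization principle of C.~Herz~\cite{Herz}.

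\begin{lem}\label{lem:PF}
Let $\varphi$ be a ground state. There is a sequence of non-negative unit vectors $\xi_n\in\Hs$ such that $\varphi(a)=\lim_n\langle a\xi_n,\xi_n\rangle$ for all $a\in A$. In particular, $\varphi$ is pointwise positive.
\end{lem}

\begin{proof}
By the Hahn--Banach theorem, convex combinations of vector states are weak-* dense in the state space of $A$ (see~\cite[3.4.1]{Dixmier}), which is compact and metrizable. Hence $\varphi(a)=\lim_n\sum_i\langle a\eta_{n,i},\eta_{n,i}\rangle$ for suitable finite families $(\eta_{n,i})_i$ in $\Hs$ with $\sum_i\|\eta_{n,i}\|^2=1$. The function $\xi_n=(\sum_i|\eta_{n,i}|^2)^{1/2}$ is a non-negative unit vector of $\Hs$. Upon extracting, the vector states of the $\xi_n$ converge to a state $\psi$. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_i\eta_{n,i}(g^{-1}x)\overline{\eta_{n,i}(x)}\Big|\leq\xi_n(g^{-1}x)\,\xi_n(x).
\]
Integrating over $x$ and passing to the limit gives $|\varphi(g)|\leq\psi(g)$ for all $g$. Therefore
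\[
1=\varphi(m)=\int_G\re\varphi(g)\,d\mu(g)\leq\int_G\psi(g)\,d\mu(g)=\psi(m)\leq 1 .
\]
Both integrands are constant on the cosets $Ug$, which have positive measure. It follows that $\re\varphi(g)=\psi(g)\geq|\varphi(g)|$ for all $g$, so that $\varphi=\psi$.
\end{proof}

\subsection{A spectral gap}
The second lemma holds for any positive element of norm one in a GCR algebra.

\begin{lem}\label{lem:gap}
If $A$ is GCR, then it has an irreducible representation $\pi$ such that $1$ is an isolated point of the spectrum of $\pi(m)$.
\end{lem}

\begin{proof}
Consider the closed two-sided ideals $I$ of $A$ with $\dist(m,I)=1$. The zero ideal is one of them, and so is the closure of the union of any chain of them. By Zorn's lemma, there is a maximal such ideal $I$. Choose an irreducible representation $\pi$ of $A/I$ attaining the norm of $m+I$, and view it as a representation of $A$. Then $1$ belongs to the spectrum of $\pi(m)$.

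Since $A$ is GCR, the ideal $J=\{a\in A\mid\pi(a)\text{ is compact}\}$ contains $I$ strictly. By maximality, $\dist(m,J)<1$. Thus $\pi(m)$ is at distance less than $1$ from a compact operator, and $1$ does not belong to its essential spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $\pi$ be given by Lemma~\ref{lem:gap}, and let $E\neq 0$ be the spectral projection of $\pi(m)$ at $1$. There is $0\leq r<1$ such that
\begin{equation}\label{eq:gap}
\|\pi(m^n)-E\|\leq r^n\qquad\text{for all } n\geq 1 .
\end{equation}

We claim that $E$ has rank one. Every unit vector in its range defines a ground state. Hence, by Lemma~\ref{lem:PF}, the operator $E\pi(a)E$ is positive for each $a\in\Cone$. For $a,b\in\Cone$, the product
\[
E\pi(a)E\cdot E\pi(b)E=\lim_n E\pi(am^nb)E
\]
is then positive as well. Two self-adjoint operators whose product is self-adjoint commute. Therefore any two elements of $E\pi(A)E$ commute, and the claim follows since $\pi(A)$ contains all compact operators.

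Let $v$ be a unit vector in the range of $E$, and let $\varphi=\langle\pi(\cdot)v,v\rangle$ be the corresponding ground state. Given $a\in\Cone$, the positive functional $b\mapsto\varphi(a^*ba)$ is pointwise positive, because $\varphi$ is so and $a^*\Cone a\subseteq\Cone$. Lemma~\ref{lem:tau}(i) and~\eqref{eq:gap} yield
\[
\varphi(a^*a)\,\tau(m^n)\leq\varphi(a^*m^na)\leq\|E\pi(a)v\|^2+r^n\|\pi(a)v\|^2=\varphi(a)^2+r^n\varphi(a^*a).
\]
Since $r<1=\|m\|$, Lemma~\ref{lem:tau}(ii) provides $n$ with $\tau(m^n)>r^n$. Setting $C=(\tau(m^n)-r^n)^{-1}$, we obtain
\begin{equation}\label{eq:square}
C\varphi(a^*a)\leq\big(C\varphi(a)\big)^2\qquad\text{for all } a\in\Cone .
\end{equation}
Now set $b=a^*a$ and apply~\eqref{eq:square} successively to $a,b,b^2,b^4,\dots$ Together with Lemma~\ref{lem:tau}(i), this gives
\[
C\tau(b^{2^k})\leq C\varphi(b^{2^k})\leq\big(C\varphi(a)\big)^{2^{k+1}}\qquad\text{for all } k\geq 0 .
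\]
Taking $2^k$-th roots, we conclude from Lemma~\ref{lem:tau}(ii) that $\|a\|^2=\|b\|\leq(C\varphi(a))^2$. Since $\varphi(a)\geq 0$, the proof is complete.
\end{proof}

\section{Hyperbolic locally compact groups}\label{sec:hyp}

\subsection{The action on the boundary}
A locally compact group $G$ is \textbf{hyperbolic} if it is Gromov-hyperbolic for the word metric of some compact generating set. It is then $\sigma$-compact, and acts continuously on its Gromov boundary $\partial G$, which is a compact metrizable space. We need three standard facts about a \emph{non-amenable} hyperbolic locally compact group $G$.

\begin{description}
\item[(H1)] The stabilizer of each point of $\partial G$ is amenable (\cite[Theorem~6.8]{Adams}, see also~\cite[Lemma~3.10]{CCMT}).

\item[(H2)] The action on $\partial G$ is minimal, and $G$ contains two hyperbolic elements with no common fixed point in $\partial G$. A hyperbolic element $s$ has exactly two fixed points $s^+,s^-\in\partial G$, and $s^n\to s^+$ uniformly on compact subsets of $\partial G\setminus\{s^-\}$ (\cite[\S\S8.1--8.2]{Gromov}, see also~\cite[\S3]{CCMT}).

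\item[(H3)] There is a compact normal subgroup $W$ such that $G/W$ is either a virtually connected simple Lie group of rank one or a tdlc group~\cite[Proposition~5.10]{CCMT}.
\end{description}

The following consequence of (H2) is well known.

\begin{lem}\label{lem:contract}
Let $G$ be a non-amenable hyperbolic locally compact group. For every non-empty open set $O\subseteq\partial G$, there is $g\in G$ with $g(\partial G\setminus O)\subseteq O$.
\end{lem}

\begin{proof}
By minimality, there is a hyperbolic element $s$ with $s^+\in O$. Choose a hyperbolic element $t$ that does not fix $s^-$. For $n$ large, both fixed points $s^nt^\pm$ of $s^nts^{-n}$ lie in $O$. A sufficiently high power of $s^nts^{-n}$ has the required property.
\end{proof}

\subsection{Type~I hyperbolic groups}
We now combine Theorem~\ref{thm:norm} with the estimate of Powers~\cite{Powers}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
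We may assume that $G$ is non-amenable. Let $W$ be as in (H3). The group $G/W$ is again hyperbolic, non-amenable and of type~I, and the preimage in $G$ of a closed cocompact amenable subgroup of $G/W$ is closed, cocompact and amenable. In the Lie case, the Iwasawa decomposition provides a closed cocompact solvable subgroup. We may thus assume that $G$ is a tdlc group. Fix a compact open subgroup $U$, and let $\varphi$ and $C$ be as in Theorem~\ref{thm:norm}.

Suppose that $\partial G$ contains $N$ distinct $U$-orbits. Since $U$ is compact, they have pairwise disjoint $U$-invariant open neighbourhoods $O_1,\dots,O_N$. By Lemma~\ref{lem:contract}, there are $g_i\in G$ with $g_i(\partial G\setminus O_i)\subseteq O_i$. Set $a_i=T_{g_i}/\|T_{g_i}\|\in\Cone$.

Fix $z\in\partial G$, and let $q_i$ be the operator of multiplication by the indicator function of $\{x\in G\mid xz\in O_i\}$ on $L^2(G)$. The projections $q_i$ are pairwise orthogonal, and they commute with $p$ because $O_i$ is $U$-invariant. The choice of $g_i$ ensures that $(1-q_i)\lambda(g_i)(1-q_i)=0$. Hence $(1-q_i)a_i(1-q_i)=0$ on $\Hs$, that is, $a_i=a_iq_i+q_ia_i(1-q_i)$. For unit vectors $\xi,\eta\in\Hs$, we deduce
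\[
\sum_{i=1}^N|\langle a_i\xi,\eta\rangle|\leq\sum_{i=1}^N\big(\|q_i\xi\|+\|q_i\eta\|\big)\leq 2\sqrt N .
\]
Therefore
\[
N=\sum_{i=1}^N\|a_i\|\leq C\varphi\Big(\sum_{i=1}^N a_i\Big)\leq C\Big\|\sum_{i=1}^N a_i\Big\|\leq 2C\sqrt N .
\]
This shows that $U$ has at most $4C^2$ orbits in $\partial G$. In particular $Gz=UFz$ for some finite set $F\subseteq G$, so that $G=UFG_z$. The closed subgroup $G_z$ is thus cocompact, and it is amenable by (H1).
\end{proof}

\section{The type~I conjecture}\label{sec:conj}

This section is devoted to Theorem~\ref{thm:conj} and is independent of Section~\ref{sec:hyp}. The essential case is the following.

\begin{thm}\label{thm:tdlc}
Let $G$ be a $\sigma$-compact tdlc group and $U\leq G$ be a compact open subgroup. If $A$ is GCR, then $G$ has a closed cocompact amenable subgroup.
\end{thm}

Until that theorem is proved, we work under its hypotheses. We fix the ground state $\varphi$ and the constant $C$ constructed in the proof of Theorem~\ref{thm:norm}, together with a sequence $(\xi_n)$ associated with $\varphi$ by Lemma~\ref{lem:PF}.

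\subsection{Superharmonic functions}
Let $Y$ be the set of functions $h\colon G\to[0,\infty)$ that are constant on each coset $Ux$ and satisfy
\[
h(e)=1,\qquad\int_G h(gx)\,d\mu(g)\leq h(x)\quad\text{for all } x\in G .
\]
The function $x\mapsto\varphi(x)$ belongs to $Y$. Indeed, $\int_G T_{gx}\,d\mu(g)=mT_x$ by~\eqref{eq:product} and the $U$-invariance of $\mu$, while $\varphi(mT_x)=\varphi(T_x)$ because $\pi(m)v=v$. Every $h\in Y$ satisfies the Harnack inequality
\begin{equation}\label{eq:Harnack}
\mu(Ug)\,h(gx)\leq h(x)\qquad\text{for all } g,x\in G,
\end{equation}
and hence $0<\mu(Ug^{-1})\leq h(g)\leq 1/\mu(Ug)$. In view of Fatou's lemma, $Y$ is thus a compact convex subset of the metrizable space $\Rb^{U\backslash G}$.

The formula
\[
(g\cdot h)(x)=h(xg)/h(g)
\]
defines an action of $G$ on $Y$. It is continuous since, for fixed $x$, the cosets $Uxg$ and $Ug$ are locally constant in $g$. Each $g$ acts by a projective transformation, so it maps segments onto segments. Consequently, the closed convex hull of an invariant set is invariant, and so is the set of extreme points of an invariant convex set.

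The next lemma is an instance of the classical ground state transform (see e.g.~\cite[Chapter~4]{KLW}).

\begin{lem}\label{lem:transform}
For all $h\in Y$ and $g\in G$, we have
\[
\lim_n\int_G\Big(\xi_n(gx)-\frac{h(gx)}{h(x)}\,\xi_n(x)\Big)^2dx=0 .
\]
\end{lem}

\begin{proof}
Let $D_n(g)$ be the same integral, with the integrand multiplied by $h(x)/h(gx)$. By~\eqref{eq:Harnack}, this weight is at least $\mu(Ug)$, so it suffices to show that $D_n(g)\to 0$. Expanding the square and using the left invariance of $dx$, we find
\[
D_n(g)=\int_G\frac{h(g^{-1}x)+h(gx)}{h(x)}\,\xi_n(x)^2\,dx-2\langle T_g\xi_n,\xi_n\rangle .
\]
Since $\mu$ is invariant under inversion and $h\in Y$, it follows that
\[
\int_G D_n\,d\mu\leq 2-2\langle m\xi_n,\xi_n\rangle\longrightarrow 2-2\varphi(m)=0 .
\]
By definition, $D_n$ is non-negative and constant on $Ug$. As $\mu(Ug)>0$, we are done.
\end{proof}

\subsection{A compact orbit}
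We shall pass to a minimal invariant convex set, in the manner of H.~Furstenberg~\cite{Furstenberg}. The identity~\eqref{eq:Schur} below is a form of asymptotic Schur orthogonality (compare~\cite{KYD}), and the measures $\nu_g$ play the role of the normalized square roots of the Poisson kernel in~\cite{BadMuch}.

\begin{prop}\label{prop:orbit}
Some $G$-orbit in $Y$ is a union of at most $C^2$ orbits of $U$.
\end{prop}

\begin{proof}
By compactness and Zorn's lemma, $Y$ contains a minimal non-empty closed convex $G$-invariant subset $\Omega$. Pick $h\in\Omega$. The images of the probability measures $\xi_n(x)^2dx$ under the map $x\mapsto x\cdot h$ are $U$-invariant. Along a subsequence, they converge to a $U$-invariant probability measure $\nu$ on $\Omega$. For all $s,t\in G$, Lemma~\ref{lem:transform} gives, along that subsequence,
\begin{equation}\label{eq:Schur}
\begin{aligned}
\int_\Omega k(s)k(t)\,d\nu(k)&=\lim_n\int_G\frac{h(sx)}{h(x)}\,\xi_n(x)\,\frac{h(tx)}{h(x)}\,\xi_n(x)\,dx\\
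&=\lim_n\int_G\xi_n(sx)\,\xi_n(tx)\,dx=\varphi(st^{-1}).
\end{aligned}
\end{equation}
For $g\in G$, define a measure $\nu_g$ on $\Omega$ by
\[
d\nu_g(k)=\frac{k(g^{-1})}{\varphi(g)}\,d\nu(k).
\]
Taking $t=g^{-1}$ in~\eqref{eq:Schur}, we see that $\nu_g$ is a probability measure with barycentre $g\cdot\varphi$. In particular $\varphi\in\Omega$. By minimality, $\Omega$ is the closed convex hull of $G\cdot\varphi$.

Let $O\subseteq\Omega$ be open and $U$-invariant. Since $\nu$ is $U$-invariant and $(u\cdot k)(g^{-1})=k(g^{-1}u)$ for $u\in U$, we have $\varphi(g)\nu_g(O)=\int_O\int_U k(g^{-1}u)\,du\,d\nu(k)$. The Cauchy--Schwarz inequality, followed by~\eqref{eq:Schur} and~\eqref{eq:product}, yields
\[
\varphi(g)^2\nu_g(O)^2\leq\nu(O)\int_U\!\int_U\varphi(g^{-1}uw^{-1}g)\,du\,dw=\nu(O)\,\varphi(T_g^*T_g).
\]
By Theorem~\ref{thm:norm}, we have $\varphi(T_g^*T_g)\leq\|T_g\|^2\leq C^2\varphi(g)^2$. Thus
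\begin{equation}\label{eq:mass}
\nu_g(O)^2\leq C^2\nu(O)\qquad\text{for all } g\in G .
\end{equation}

Let now $k$ be an extreme point of $\Omega$. By Milman's converse to the Krein--Milman theorem, $k$ is the limit of a sequence $g_j\cdot\varphi$. By Bauer's characterization of extreme points, $\delta_k$ is the only probability measure on $\Omega$ with barycentre $k$ (see~\cite[\S1]{Phelps} for both facts). Hence $\nu_{g_j}\to\delta_k$, and~\eqref{eq:mass} shows that every $U$-invariant open neighbourhood of $k$ has $\nu$-measure at least $C^{-2}$. Finitely many distinct $U$-orbits always have pairwise disjoint $U$-invariant open neighbourhoods. The set of extreme points of $\Omega$ therefore consists of at most $C^2$ orbits of $U$. That set is non-empty and $G$-invariant, so the result follows.
\end{proof}

\subsection{Amenability of the stabilizer}

\begin{prop}\label{prop:amenable}
Let $h\in Y$. If $G\cdot h$ is a finite union of $U$-orbits, then the stabilizer $P$ of $h$ is closed, cocompact and amenable.
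\end{prop}

\begin{proof}
The subgroup $P$ is closed since the action is continuous. It is cocompact since $G$ is the union of a finite number $N$ of double cosets $UyP$. Upon extracting, there is $y$ such that $\int_{UyP}\xi_n^2\,dx\geq 1/N$ for all $n$. Replace $h$ by $y\cdot h$, the group $P$ by $yPy^{-1}$, and $\xi_n$ by the normalization of $x\mapsto\xi_n(xy)$. This does not change the vector state of $\xi_n$ on $A$, so Lemma~\ref{lem:transform} remains valid. We may thus assume that $y=e$.

Let $\beta$ be the measure on $P$ with density $q\mapsto\vol(Uq)$ with respect to the right Haar measure of $P$ giving mass one to $U\cap P$. The image of $du\,d\beta(q)$ under the product map $U\times P\to UP$ is the restriction of $dx$ to $UP$: indeed, both measures are left $U$-invariant and give the same mass to each coset $Uq$. Since modular functions are homomorphisms, we can write $d\beta(q)=\chi(q)^2dq$, where $dq$ is a left Haar measure on $P$ and $\chi\colon P\to\Rb_{>0}$ is a continuous homomorphism. The functions $f_n=\chi\,\xi_n|_P$ then satisfy
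\[
1/N\leq\|f_n\|^2_{L^2(P)}=\int_{UP}\xi_n^2\,dx\leq 1 .
\]

Fix $g\in P$. If $x=uq$ with $u\in U\cap g^{-1}Ug$ and $q\in P$, then $gx\in Ugq$. Hence $\xi_n(x)=\xi_n(q)$, $\xi_n(gx)=\xi_n(gq)$ and $h(gx)/h(x)=(q\cdot h)(g)=h(g)$. Since $U\cap g^{-1}Ug$ has positive measure, Lemma~\ref{lem:transform} implies
\[
\int_P\big(\xi_n(gq)-h(g)\xi_n(q)\big)^2\chi(q)^2\,dq\longrightarrow 0 .
\]
Equivalently, $f_n(g\,\cdot)-\chi(g)h(g)f_n\to 0$ in $L^2(P)$. The vectors $f_n(g\,\cdot)$ and $f_n$ have the same norm, which is bounded away from zero. Therefore $\chi(g)h(g)=1$, and $f_n(g\,\cdot)-f_n\to 0$ for every $g\in P$. Any weak-* accumulation point of the probability densities $f_n^2/\|f_n\|^2$ is thus a left invariant mean on $L^\infty(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tdlc}]
Combine Propositions~\ref{prop:orbit} and~\ref{prop:amenable}.
\end{proof}

\begin{rmk}
If $A$ is commutative, then $\varphi$ is a character, so that~\eqref{eq:square} holds with $C=1$. The proof then gives $G=UP$, and we recover the Iwasawa decomposition of~\cite{Monod} for the Gelfand pair $(G,U)$.
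\end{rmk}

It remains to reduce Theorem~\ref{thm:conj} to tdlc groups. We proceed as in~\cite[Proposition~6.9]{CKM}, except that we need not pass to a unimodular subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Let $G$ be $\sigma$-compact and of type~I, and let $R$ be its largest closed amenable normal subgroup. By~\cite[Theorem~3.3.3]{BurgerMonod}, the group $G/R$ has an open subgroup of finite index of the form $S\times Q$, where $S$ is a connected semisimple Lie group with trivial centre and $Q$ is a tdlc group. The maximal $C^*$-algebra of an open subgroup embeds in that of the ambient group, because each representation of the subgroup is contained in the restriction of the representation that it induces. Hence $C^*(Q)$ is a quotient of a subalgebra of a quotient of $C^*(G)$, and it is GCR.

Since $Q$ is $\sigma$-compact, Theorem~\ref{thm:tdlc} provides a closed cocompact amenable subgroup $P_Q\leq Q$. The Iwasawa decomposition provides a closed cocompact solvable subgroup $P_S\leq S$. The preimage of $P_S\times P_Q$ in $G$ is closed and cocompact, and it is amenable because $R$ and $P_S\times P_Q$ are so.
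\end{proof}

\end{document}
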